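\documentclass[11pt,english]{smfart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\H{\mathcal H}
\def\W{\mathcal W}
\def\D{\mathcal D}
\def\HS{\mathrm{HS}}
\def\one{\mathbf 1}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Almost sure scattering or blow-up for NLS]{Almost sure scattering or blow-up, and transport of Gaussian measures, for the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for Gaussian initial data of arbitrary size, the solution of the focusing cubic Schr\"odinger equation on $\R^2$, or of the focusing quintic equation on $\R$, almost surely either blows up in finite time or scatters. Thus solitons, and all other non-scattering global solutions, have probability zero. This is deduced from a second result: in dimension $d\le3$, for every odd power and both signs, the Gaussian measures associated with the harmonic oscillator are quasi-invariant under the nonlinear flow, wherever it is defined. For the defocusing cubic equation on $\R^3$ it follows that the wave operators preserve the class of these measures, at every regularity above $-1/2$.
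\end{abstract}

\begin{altabstract}
Pour des donn\'ees gaussiennes de taille arbitraire, la solution de l'\'equation de Schr\"odinger focalisante, cubique sur $\R^2$ ou quintique sur $\R$, presque s\^urement explose en temps fini ou diffuse. Ceci d\'ecoule de la quasi-invariance, en dimension $d\le 3$, des mesures gaussiennes associ\'ees \`a l'oscillateur harmonique. Pour l'\'equation cubique d\'efocalisante sur $\R^3$, les op\'erateurs d'onde pr\'eservent la classe de ces mesures, \`a toute r\'egularit\'e sup\'erieure \`a $-1/2$.
\end{altabstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{Introduction}
This article is concerned with large random solutions of
\begin{equation}\label{nls}
\left\{\begin{aligned}
&i\partial_tU+\Delta U=\kappa|U|^{p-1}U,\qquad (t,x)\in\R\times\R^d,\\
&U(0)=u_0,
\end{aligned}\right.
\end{equation}
where $\kappa=\pm1$, $p\ge3$ is odd and $d\in\{1,2,3\}$.

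Burq, Poiret and Thomann \cite{BPT} randomise the Hermite coefficients of the datum. For both signs of $\kappa$, and at supercritical regularity, they obtain a global scattering solution with positive probability. Two questions then arise.

The first is to describe what happens on the rest of the probability space. For several defocusing equations, scattering is known to be almost sure \cite{PRT,BKTV}. For focusing equations it cannot be, because of blow-up, and one would like to know whether blow-up is the only obstruction.

The second is to identify the law of the solution and of its final state. In dimension one, Burq and Thomann \cite{BT} showed that the nonlinear evolution of a Gaussian measure is absolutely continuous with respect to its linear evolution. Their argument, like those of \cite{BTT} and of the radial works \cite{Deng,Latocca}, is tied to a Gibbs measure.

We answer the second question for a scale of Gaussian measures in dimension $d\le3$, without symmetry and up to $t=\pm\infty$. We then deduce the answer to the first question in the mass-critical case.
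\medskip

Let $H=-\Delta+|x|^2$, and let $(h_n)_{n\geq 0}$ be a real orthonormal basis of $L^2(\R^d)$ with $Hh_n=\lambda_n^2h_n$. The numbers $\lambda_n^2$ are positive integers. The spaces $\W^{s,r}$ and $\H^s=\W^{s,2}$ are given by the norms $\|H^{s/2}u\|_{L^r}$. Given independent complex Gaussian variables $g_n\sim\mathcal N_\C(0,1)$, put $\xi=\sum g_nh_n$ and let $\mu_a$ be the law of
\[
H^{-a/2}\xi=\sum_n\lambda_n^{-a}g_nh_n .
\]
This is the randomisation of \cite{BPT} with coefficients $\lambda_n^{-a}$. The series belongs almost surely to $\H^\sigma$ if $\sigma<a-d$, and almost surely does not otherwise. Throughout the article we assume that
\begin{equation}\label{hyp}
a>d-\tfrac12\quad\text{if }p=3\text{ and }d\in\{2,3\},\qquad\qquad a>d\quad\text{otherwise}.
\end{equation}
Thus we allow all the measures $\mu_a$ carried by $L^2$ and, for the cubic equation in dimensions 2 and 3, also data of infinite mass. We regard $\mu_a$ as a Borel measure on $\H^{-1}$. In Section~\ref{S4} we define a set $\D$, of full measure, on which the Cauchy problem has a unique maximal solution.

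\subsection{Almost sure scattering or blow-up for the focusing mass-critical equation}
Our main result is the following.

\begin{thm}\label{thm1}
Let $\kappa=-1$. Assume that $(d,p)=(2,3)$ and $a>3/2$, or that $(d,p)=(1,5)$ and $a>1$. Fix $f\in\H^a$ and $\varepsilon>0$, and let $U$ be the solution of \eqref{nls} with datum $u_0=f+\varepsilon H^{-a/2}\xi$, on its maximal interval $[0,T^*)$. Then, almost surely, one of the following holds:
\begin{enumerate}[$(i)$]
\item $T^*<\infty$ and $\|U\|_{L^{p+1}([0,T^*)\times\R^d)}=\infty$;
\item $T^*=\infty$ and there is $L_+\in\H^{1/2}$ such that
\[
\lim_{t\to+\infty}\big\|e^{-it\Delta}U(t)-(u_0+L_+)\big\|_{\H^{1/2}}=0 .
\]
\end{enumerate}
Moreover, the law of $T^*$, restricted to $(0,\infty)$, has a density with respect to the Lebesgue measure.
\end{thm}

There is no condition on the mass. The function $f$ may be any Schwartz function, and the noise may be as small and as regular as one wishes. When $a>d$, $U$ is the usual $L^2$ solution. Case $(ii)$ always has positive probability, and so does case $(i)$ when $a>d+1$ (see Section~\ref{S71}).

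Below the mass of the ground state, every $L^2$ solution scatters \cite{Dodson}. Above it, there are many global solutions which do not scatter: ground and excited solitons, the multi-solitons coming from \cite{Merle}, the pseudo-conformal images of the solutions of \cite{BW}, and the solutions of \cite{MaR} which blow up in infinite time. Some are known to be unstable, see \cite{MRS}, but no classification is available at large mass. Theorem~\ref{thm1} shows that all such solutions, known or not, lie in one null set.

The link with conformal invariance is classical. If a solution is global, then multiplying its datum by $e^{ib|x|^2}$, with $b>0$, produces a scattering solution (see \cite{CW,Tao}). So the data which we exclude form a nowhere dense subset of $L^2$. This does not give their measure, because the multiplication sends $\mu_a$ to a measure which is singular with respect to it. We use another conformal symmetry, the nonlinear flow with harmonic potential, and the work consists in proving that it preserves the null sets of $\mu_a$.

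\subsection{Transport of Gaussian measures in dimension $d\le3$}
Given $\gamma\in C^1(\R;\R)$, consider
\begin{equation}\label{nlsh}
i\partial_tu-Hu=\gamma(t)|u|^{p-1}u .
\end{equation}
For $t_0,t_1\in\R$, let $\D_{t_0,t_1}$ be the set of data $u(t_0)\in\D$ for which the solution exists on the closed interval between $t_0$ and $t_1$. On this set put $\Phi_{t_1,t_0}(u(t_0))=u(t_1)$.

\begin{thm}\label{thm2}
Let $d\le3$, let $p\ge3$ be odd, and assume \eqref{hyp}. For all $t_0,t_1\in\R$ and every Borel set $E\subset\D_{t_0,t_1}$,
\[
\mu_a(E)=0\quad\Longleftrightarrow\quad\mu_a\big(\Phi_{t_1,t_0}(E)\big)=0 .
\]
\end{thm}

The sign of $\gamma$ is arbitrary and the equation may be energy-supercritical. If $d(p-1)\ge4$, the lens transform turns Theorem~\ref{thm2} into a statement on the maps
\[
S_t:u_0\longmapsto e^{-it\Delta}U(t),\qquad t\in[-\infty,+\infty],
\]
where $S_{\pm\infty}$ denote the limits. For the main equation of \cite{BPT} it takes the following form.

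\begin{thm}\label{thm3}
Let $d=3$, $p=3$, $\kappa=1$ and $a>5/2$. For every $u_0\in\D$ the solution of \eqref{nls} is global, and $S_tu_0-u_0$ converges in $\H^1$ as $t\to\pm\infty$. For each $t\in[-\infty,+\infty]$, $S_t$ is a bijection of $\D$ and the image of $\mu_a$ under $S_t$ is equivalent to $\mu_a$. The same holds for the wave operators $S_{\pm\infty}^{-1}$ and the scattering operator $S_{+\infty}\circ S_{-\infty}^{-1}$.
\end{thm}

Hence every almost sure property of the datum is also an almost sure property of the final state. This is the point of the theorem. Global existence and scattering were proved in \cite{BKTV} for $a>11/4$, and we only need a small variant of their energy argument.

The study of quasi-invariance for Hamiltonian PDE was initiated by Tzvetkov \cite{Tz}. For Schr\"odinger equations on tori we refer to \cite{PTV,FT} in dimension one, to \cite{TV} in dimension two and to \cite{ST} in dimension three; see \cite{Coe} for results of singularity. The proofs of quasi-invariance in these works use Liouville's theorem together with energy estimates or normal forms, or else Ramer's theorem \cite{Ramer}. We are not aware of an earlier result on $\R^2$ or $\R^3$ without radial symmetry.

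Our argument is different. We reveal the datum one frequency scale after another, and we average the nonlinearity over the scales which are still hidden. The solution at a fixed time is then an It\^o process indexed by the scale. Its covariance is governed by the linearised equation, and we show that it differs from the free covariance by an operator which, once rescaled, converges in the Hilbert--Schmidt norm. The noise which remains to be revealed absorbs the errors. Apart from the local theory, dispersion enters only through an estimate for products of two Hermite functions (Lemma~\ref{bil}).

Several ideas here come from elsewhere. Representing a Gaussian field as a martingale in the scale is standard in the Polchinski approach to field theory \cite{BG,BBD,BCG}. Absorbing an error by later noise is the principle of the time-shifted Girsanov argument of \cite{MS}, and martingales are compared with Gaussian laws through their covariance in \cite{EMZ}.

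Let us also state the limits of our results. The condition $a>d-1/2$ corresponds to regularity above $-1/2$, the probabilistic scaling of the cubic equation \cite{DNY}, but we do not prove that it is optimal. We do not treat arbitrary Hermite coefficients. Theorem~\ref{thm1} uses conformal invariance, and its analogue for the focusing cubic equation on $\R^3$ remains open.

\subsection{Notations}
We regard $L^2=L^2(\R^d;\C)$ as a \emph{real} Hilbert space, with scalar product $(f,g)=\operatorname{Re}\int f\bar g$ and orthonormal basis $(e_i)=\{h_n,ih_n\}$. Adjoints and the Hilbert--Schmidt norm $\|\cdot\|_{\HS}$ refer to this structure. For dyadic $K\geq 1$, $\Pi_K$ is the projector onto the modes $K\le\lambda_n<2K$. For $k>0$ we set $P_k=e^{-H/k^2}$. The letter $\delta$ denotes a small positive number, never random, which may decrease from one formula to the next.

\subsection{Organization of the rest of the article}
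Section~\ref{S2} collects standard facts. The Hilbert--Schmidt estimates are proved in Section~\ref{S3}, and the Cauchy theory in Section~\ref{S4}. Section~\ref{S5} contains the estimates on the random data and a criterion for absolute continuity. We prove Theorem~\ref{thm2} in Section~\ref{S6}, and Theorems~\ref{thm1} and~\ref{thm3} in Section~\ref{S7}.

\section{Preliminary results}\label{S2}

\subsection{The lens transform}
Assume that $d(p-1)\ge4$. For $|\tau|<\pi/4$ put
\begin{equation}\label{lens}
u(\tau,x)=(\cos2\tau)^{-d/2}\,U\Big(\frac{\tan2\tau}2,\frac x{\cos2\tau}\Big)e^{-i|x|^2\tan(2\tau)/2}.
\end{equation}
Then $U$ solves \eqref{nls} if and only if $u$ solves \eqref{nlsh} with the same datum and
\begin{equation}\label{gamma}
\gamma(\tau)=\kappa(\cos2\tau)^{\frac{d(p-1)}2-2},
\end{equation}
see \cite{Tao} or \cite[Section 2.1]{BPT}. The exponent is a non-negative integer, so $\gamma$ is smooth on $\R$. One has
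\begin{equation}\label{profile}
e^{-it\Delta}U(t)=e^{i\tau H}u(\tau),\qquad \tau=\tfrac12\arctan2t .
\end{equation}
In the mass-critical case $d(p-1)=4$, the function $\gamma$ is constant and \eqref{lens} preserves the space-time $L^{p+1}$ norm. By a solution of \eqref{nls} we mean the function $U$ associated with a solution $u$ of \eqref{nlsh} in the sense of Section~\ref{S4}.

\subsection{Strichartz estimates and products}
For $s\ge0$ and $1<r<\infty$, the norm of $\W^{s,r}$ is equivalent to $\|u\|_{W^{s,r}}+\|\langle x\rangle^su\|_{L^r}$, see \cite{DG}. The fractional Leibniz rule therefore holds in these spaces. With the Sobolev embeddings it gives, if $r\ge2$ and $sr>d$,
\begin{equation}\label{mult}
\|f\|_{L^\infty}\lesssim\|f\|_{\W^{s,r}},\qquad\|fg\|_{\H^s}\lesssim\|f\|_{\W^{s,r}}\|g\|_{\H^s}.
\end{equation}
For integers $m\geq 0$, the Leibniz formula and interpolation give
\begin{equation}\label{tame}
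\begin{aligned}
\|fg\|_{\H^m}&\lesssim\|f\|_{L^\infty}\|g\|_{\H^m}+\|f\|_{\H^m}\|g\|_{L^\infty},\\
\|fg\|_{\H^m}&\lesssim\|f\|_{L^\infty}\|g\|_{\H^m}+\|f\|_{W^{m,\infty}}\|g\|_{L^2}.
\end{aligned}
\end{equation}
A pair $(q,r)$ with $q>2$ is admissible if $2/q+d/r=d/2$. For admissible pairs $(q,r)$ and $(\tilde q,\tilde r)$, and a bounded interval $I\ni t_0$, we have (see \cite[Section 2.2]{BPT})
\[
\|v\|_{L^q(I;\W^{s,r})}\lesssim\|v(t_0)\|_{\H^s}+\|(i\partial_t-H)v\|_{L^{\tilde q'}(I;\W^{s,\tilde r'})}.
\]

\subsection{Two facts on Gaussian measures}
The first fact follows from the theorems of Cameron--Martin and Feldman--H\'ajek, see \cite[Chapter 2]{DZ}.

\begin{lem}\label{FH}
Let $y\in\H^a$ and $\Sigma=H^{-a/2}(I+D)H^{-a/2}$, where $D$ is symmetric and Hilbert--Schmidt and $I+D\ge c>0$. Then the law of $y+\Sigma^{1/2}\xi$ is equivalent to $\mu_a$.
\end{lem}

\begin{lem}\label{heat}
Let $\Pi$ be the projector onto the complex span of finitely many $h_n$, and let $f:\Pi L^2\to[0,1]$ be continuous. For $y\in\Pi L^2$ and $\Sigma$ positive definite on $\Pi L^2$, put $F(\Sigma,y)=\E f(y+\Sigma^{1/2}\Pi\xi)$. Then $F$ is smooth, $\partial_\Sigma F=\frac14\nabla_y^2F$, and
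\[
\|\Sigma^{1/2}\nabla_yF\|_{L^2}+\|\Sigma^{1/2}\nabla_y^2F\,\Sigma^{1/2}\|_{\HS}\le C
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
The vector $g=\sqrt2\,\Pi\xi$ is a standard real Gaussian vector, and the identity is the heat equation. Differentiating the density gives
\[
\Sigma^{1/2}\nabla F=\sqrt2\,\E[fg],\qquad\Sigma^{1/2}\nabla^2F\,\Sigma^{1/2}=2\,\E[f\,(g\otimes g-I)].
\]
Bessel's inequality concludes the proof.
\end{proof}

\section{The Hilbert--Schmidt estimates for the harmonic oscillator}\label{S3}

We set $\sigma_0=\max(d-2,0)/4$.

\subsection{Products of two Hermite functions}

\begin{lem}\label{bil}
For $0<\beta\le1/2$, $j\in\Z\setminus\{0\}$ and $F\in L^2$,
\begin{align}
\sum_{\lambda_m^2+\lambda_n^2=j}e^{-\beta j}\Big|\int Fh_mh_n\Big|^2&\lesssim\beta^{-2\sigma_0}|\log\beta|\,\|F\|_{L^2}^2,\label{plus}\\
\sum_{\lambda_m^2-\lambda_n^2=j}e^{-\beta(\lambda_m^2+\lambda_n^2)}\Big|\int Fh_mh_n\Big|^2&\lesssim|j|^{-1}\beta^{-d/2}|\log\beta|\,\|F\|_{L^2}^2.\label{minus}
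\end{align}
\end{lem}

\begin{proof}
For $\zeta=\beta+it$, the kernel of $e^{-\zeta H}$ is given by Mehler's formula
\begin{equation}\label{mehler}
M_\zeta(x,y)=(2\pi\sinh2\zeta)^{-d/2}\exp\Big(-\frac{\tanh\zeta}4|x+y|^2-\frac{\coth\zeta}4|x-y|^2\Big).
\end{equation}
The left sides of \eqref{plus} and \eqref{minus} are the coefficients of $e^{-ijt}$ in the $2\pi$-periodic functions
\[
J_+(t)=\iint M_\zeta^2\,F(x)\overline{F(y)}\,dxdy,\qquad J_-(t)=\iint|M_\zeta|^2F(x)\overline{F(y)}\,dxdy .
\]
Put $D=|\sinh2\zeta|^2=\sinh^22\beta+\sin^22t$. We have
\[
M_\zeta(x,y)^2=(2\pi\sinh2\zeta)^{-d/2}M_\zeta(\sqrt2x,\sqrt2y),
\]
and $e^{-\zeta H}$ is a contraction. So $|J_+(t)|\lesssim D^{-d/4}\|F\|^2_{L^2}$, and integration in $t$ gives \eqref{plus}.

Next,
\[
|M_\zeta|^2=(2\pi)^{-d}D^{-d/2}e^{-\frac12A_+|x+y|^2-\frac12A_-|x-y|^2},\qquad A_\pm=\frac{\sinh2\beta}{\cosh2\beta\pm\cos2t}.
\]
The product of the two denominators is $D$. Hence $A_++A_-=\sinh(4\beta)/D$, and the logarithmic derivatives in $t$ of $D$ and $A_\pm$ are $O(|\sin 2t|/D)=O(D^{-1/2})$. It follows that
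\[
\sup_x\int\big|\partial_t|M_\zeta|^2\big|\,dy\lesssim D^{-1/2}D^{-d/2}(A_++A_-)^{-d/2}\lesssim D^{-1/2}\beta^{-d/2}.
\]
By Schur's test, $\int_0^{2\pi}|J_-'|\,dt\lesssim\beta^{-d/2}|\log\beta|\,\|F\|_{L^2}^2$. One integration by parts gives \eqref{minus}.
\end{proof}

Let $G\in L^1_tL^\infty_x\cap L^2_{t,x}$ have compact support in time. We define
\[
\widehat G(j)=\int e^{ijt}G(t)\,dt,\qquad[G]_\sigma^2=\sum_{j\in\Z}\langle j\rangle^{2\sigma}\|\widehat G(j)\|_{L^2}^2,
\]
and the bounded operators $\mathcal T_\pm(G)=\int e^{itH}G(t)e^{\pm itH}dt$.

\begin{prop}\label{HSprop}
Let $\sigma_0<\sigma<1/2$ and $\delta=\sigma-\sigma_0$. Then $\|\mathcal T_+(G)\|_{\HS}\lesssim[G]_\sigma$ and, for $k\ge2$,
\[
\|\mathcal T_+(G)(I-P_k)\|_{\HS}+\|(I-P_k)\mathcal T_+(G)\|_{\HS}+\big\|[\mathcal T_-(G),P_k]\big\|_{\HS}\lesssim k^{-\delta}[G]_\sigma .
\]
\end{prop}

\begin{proof}
The matrix entries of $\mathcal T_\pm(G)$ are $\int\widehat G(j)h_mh_n$, with $j=\lambda_m^2\pm\lambda_n^2$. We group them according to $j$.

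For $\mathcal T_+$, apply \eqref{plus} with $\beta=1/j$. The group $j$ contributes at most $Cj^{2\sigma_0}\log j\,\|\widehat G(j)\|_{L^2}^2$ to the square of the norm. Since $(1-e^{-\lambda^2/k^2})^2\le(j/k^2)^\delta$ for $\lambda^2\le j$, the three bounds on $\mathcal T_+$ follow.

In the commutator, the squared entries are multiplied by
\[
\theta=\big(e^{-\lambda_m^2/k^2}-e^{-\lambda_n^2/k^2}\big)^2,
\]
which vanishes for $j=0$. If $0<|j|\le k^2$, take $\beta=k^{-2}$. Then $\theta\lesssim\beta^2j^2e^{-\beta(\lambda_m^2+\lambda_n^2)}$, and by \eqref{minus} the coefficient of $\|\widehat G(j)\|^2_{L^2}$ is at most a constant times
\[
|j|k^{d-4}\log k\le|j|^{2\sigma}k^{d-2-4\sigma}\log k\lesssim|j|^{2\sigma}k^{-2\delta}.
\]
If $|j|>k^2$, take $\beta=1/|j|$. Then $\theta\le e^{-2\beta\min(\lambda_m^2,\lambda_n^2)}=e^{1-\beta(\lambda_m^2+\lambda_n^2)}$, and the coefficient is at most $C|j|^{d/2-1}\log|j|\lesssim|j|^{2\sigma}k^{-2\delta}$.
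\end{proof}

The factor $k^{d-4}$ is the reason for the restriction $d\le3$.

\subsection{The linearised equation}
Let $V,W\in L^1([0,T];L^\infty)$, with $V$ real, and consider
\begin{equation}\label{lin}
i\partial_tw-Hw=\gamma(t)\,(Vw+W\bar w).
\end{equation}
The function $f=e^{itH}w$ solves $f'=\mathcal L(t)f$, where $\mathcal L=\mathcal L^-+\mathcal L^+$ and
\[
\mathcal L^-f=-i\gamma\,e^{itH}Ve^{-itH}f,\qquad\mathcal L^+f=-i\gamma\,e^{itH}We^{itH}\bar f .
\]
The operator $\mathcal L^-$ is antisymmetric and $\mathcal L^+$ is symmetric. We denote the propagator by $A(t,t')$ and put $A(t)=A(t,0)$. By Gr\"onwall's lemma, it is bounded and invertible on $L^2$. We write $\gamma_t=\one_{[0,t]}\gamma$.

\begin{prop}\label{cov}
Let $(V_k,W_k)$ be a further family of such potentials, defined for large $k$, with propagators $A_k$. Let $\sigma_0<\sigma<1/2$, and assume that, uniformly in $t\in[0,T]$,
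\begin{gather*}
[\gamma_tV_k]_\sigma+[\gamma_tW_k]_\sigma\lesssim1,\\
\|V_k-V\|_{L^1L^\infty}+\|W_k-W\|_{L^1L^\infty}+[\gamma_t(W_k-W)]_\sigma\lesssim k^{-\delta}.
\end{gather*}
Put $X_k(t)=A_k(t)P_kA_k(t)^*-P_k$ and $Z(t)=A(t)A(t)^*-I$. Then, uniformly in $t\in[0,T]$ and with a possibly smaller $\delta$,
\[
\|Z(t)\|_{\HS}\lesssim1,\qquad\|X_k(t)-Z(t)\|_{\HS}\lesssim k^{-\delta}.
\]
\end{prop}

\begin{proof}
Let $P$ be bounded and symmetric. Put $X=APA^*-P$ and $\Gamma(t)=\int_0^t(\mathcal LP+P\mathcal L^*)$. In the weak sense, $(X-\Gamma)'=\mathcal LX+X\mathcal L^*$. Duhamel's formula gives
\begin{equation}\label{duh}
X(t)=\Gamma(t)+\int_0^tA(t,t')\big(\mathcal L\Gamma+\Gamma\mathcal L^*\big)(t')\,A(t,t')^*dt' .
\end{equation}
For $Z$ and for $X_k$, the operator $\Gamma$ is respectively
\[
\Gamma_\infty(t)=2\int_0^t\mathcal L^+,\qquad\Gamma_k(t)=\Big[\int_0^t\mathcal L_k^-,P_k\Big]+\Big(\int_0^t\mathcal L_k^+\Big)P_k+P_k\int_0^t\mathcal L_k^+ .
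\]
Now $\int_0^t\mathcal L_k^-=-i\mathcal T_-(\gamma_tV_k)$, while $\int_0^t\mathcal L_k^+$ is $-i\mathcal T_+(\gamma_tW_k)$ composed with complex conjugation, which commutes with $P_k$. Proposition~\ref{HSprop} therefore gives
\[
\|\Gamma_\infty(t)\|_{\HS}\lesssim1,\qquad\|\Gamma_k(t)-\Gamma_\infty(t)\|_{\HS}\lesssim k^{-\delta}.
\]
In operator norm, $\int_0^T\|\mathcal L_k-\mathcal L\|\,dt\lesssim k^{-\delta}$, and hence $\|A_k(t,t')-A(t,t')\|\lesssim k^{-\delta}$. It remains to subtract the two formulas \eqref{duh}.
\end{proof}

\section{The fixed point argument}\label{S4}

\subsection{Function spaces}
We fix $s$ and an admissible pair $(q,r)$ as follows:
\begin{itemize}
\item if $p=3$ and $d\in\{2,3\}$, then $s=\frac{d-1}2$ and $(q,r)=\big(3,\frac{6d}{3d-4}\big)$;
\item otherwise, $\frac d2<s<\min(a-\frac d2,2)$ and $(q,r)=(\infty,2)$.
\end{itemize}
By \eqref{hyp} we may then fix $\alpha$ with $s<\alpha<\min(a-\frac d2,2)$. In both cases
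\begin{equation}\label{param}
sr>d,\qquad\frac{p-1}q\le\frac23,\qquad\H^s\subset L^{2(p-1)},\qquad(p-1)\alpha>\frac d2+2\sigma_0 .
\end{equation}

For $\nu\in\{\alpha,2\alpha\}$, let $\mathcal Z^\nu$ be the space of functions on $\R\times\R^d$ which can be written as a dyadic sum $f=\sum_{K\geq 1}f_K$ with
\begin{equation}\label{Z}
|\partial_t^j\partial_x^\beta f_K(t,x)|\le M K^{2j+|\beta|-\nu}\langle x/K\rangle^{-4},\qquad2j+|\beta|\le2 .
\end{equation}
The norm is the infimum of such $M$.

\begin{lem}\label{prod}
Let $f\in\mathcal Z^\nu$. The following bounds are linear in the norm of each function involved.
\begin{enumerate}[$(i)$]
\item We have $|f|\lesssim\langle x\rangle^{-\nu}$ and, for $0\le2\sigma<\alpha$,
\[
|f(t+h,x)-f(t,x)|\lesssim|h|^\sigma\langle x\rangle^{2\sigma-\nu}.
\]
\item Multiplication by $f(t)$ is bounded on $\W^{s,\rho}$ for $1<\rho<\infty$, uniformly in $t$.
\item If $f^i\in\mathcal Z^{\nu_i}$ and $\nu_1+\dots+\nu_m=p\alpha$, then $f^1\cdots f^m\in L^\infty(\R;\H^s)$.
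\end{enumerate}
\end{lem}

\begin{proof}
For $(i)$, use $\min(1,K^2|h|)\le(K^2|h|)^\sigma$ and $\sum_KK^{-\theta}\langle x/K\rangle^{-4}\lesssim\langle x\rangle^{-\theta}$ for $0<\theta<4$.

Multiplication by $f_K$ has norm $O(K^{-\nu})$ on $L^\rho$ and $O(K^{2-\nu})$ on $W^{2,\rho}$, hence $O(K^{s-\nu})$ on $W^{s,\rho}$. This is summable, and the multiplication commutes with $\langle x\rangle^s$, whence $(ii)$.

For $(iii)$, order the frequencies so that $K_1\ge\dots\ge K_m$. Interpolating between $L^2$ and $\H^2$, we get
\[
\|f^1_{K_1}\cdots f^m_{K_m}\|_{\H^s}\lesssim K_1^sK_m^{d/2}\prod_iK_i^{-\nu_i}.
\]
Summing successively in $K_1,\dots,K_{m-1}$ leaves $K_m^{s+d/2-p\alpha}$, which is summable by \eqref{param}.
\end{proof}

Let $\D_0$ be the space of $z_0\in\H^{-1}$ such that the functions $f_K=e^{-itH}\Pi_Kz_0$ satisfy \eqref{Z} with $\nu=\alpha$. Its norm is the best constant $M$. We set
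\[
\D=\D_0+\H^s,\qquad\mathcal X(I)=C(I;\H^s)\cap L^q(I;\W^{s,r}).
\]
The set $\D$ is invariant under $e^{itH}$ and under conjugation. It is $\sigma$-compact in $\H^{-1}$, because $\|\Pi_Kz_0\|_{L^2}\lesssim K^{1/2}\|z_0\|_{\D_0}$.

\subsection{Local well-posedness}
We shall need the nonlinearity averaged over a Gaussian of variance $\varrho\ge0$. With $g\sim\mathcal N_\C(0,1)$, put
\[
N(\varrho;\zeta)=\E\big[|\zeta+\sqrt\varrho\,g|^{p-1}(\zeta+\sqrt\varrho\,g)\big]=\sum_{j=0}^{(p-1)/2}c_j\varrho^j|\zeta|^{p-1-2j}\zeta .
\]
The $c_j$ are real and $c_0=1$. So $\partial_\zeta N$ is real, and we have the heat equation
\begin{equation}\label{heatN}
\partial_\varrho N=\partial_\zeta\partial_{\bar\zeta}N .
\end{equation}
For a time independent $0\le\varrho\in\mathcal Z^{2\alpha}$, consider
\begin{equation}\label{nlsr}
i\partial_tu-Hu=\gamma(t)N(\varrho;u),\qquad u(0)=u_0=z_0+v_0\in\D_0+\H^s .
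\end{equation}
Equation \eqref{nlsh} is the case $\varrho=0$. With $z=e^{-itH}z_0$, a solution is a function $u=z+v$ which satisfies Duhamel's formula and for which $v\in\mathcal X(I)$ on compact intervals $I$. By the Strichartz estimates, this notion does not depend on the decomposition of $u_0$. Other initial times are treated in the same way.

\begin{prop}\label{lwp}
Equation \eqref{nlsr} has a unique maximal solution. If its maximal time is finite, then $\|v(t)\|_{\H^s}$ is unbounded. If it exists on $[0,T]$, then:
\begin{enumerate}[$(i)$]
\item The solution exists on $[0,T]$ for all parameters close to $(z_0,v_0,\varrho)$ in $\D_0\times\H^s\times\mathcal Z^{2\alpha}$, and $v\in\mathcal X([0,T])$ is a Lipschitz function of them.
\item Uniformly for such parameters, $\|v(t+h)-v(t)\|_{L^2}\lesssim|h|^{\min(s/2,1/3)}$.
\item If $u_0\in\H^m$ and $\varrho\in W^{m,\infty}$ for an integer $m\ge2$, then $u\in C([0,T];\H^m)$ and
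\[
\|u\|_{L^\infty\H^m}\le\|u_0\|_{\H^m}\exp\Big(C\int_0^T(1+\|u\|_{L^\infty})^{p-1}dt\Big),
\]
where $C$ depends on $m$, $\gamma$ and a bound for $\|\varrho\|_{W^{m,\infty}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Expand $N(\varrho;z+v)$ into monomials. Those which do not contain $v$ are bounded in $\H^s$ by Lemma~\ref{prod}\,$(iii)$. In the others, put one factor $v$ in $\H^s$ and use \eqref{mult} and Lemma~\ref{prod}\,$(ii)$ for the remaining factors. For $|I|\le1$, and for $z,\varrho$ in bounded sets, \eqref{param} gives
\begin{equation}\label{nonlin}
\|N(\varrho;z+v)\|_{L^1(I;\H^s)}\lesssim|I|^{1/3}\big(1+\|v\|_{\mathcal X(I)}\big)^p .
\end{equation}
All these estimates are multilinear, so they also give the corresponding Lipschitz bounds in $(z,v,\varrho)$. By the Strichartz estimates, the Duhamel map is a contraction on an interval whose length depends only on the norms of the parameters. This gives existence, uniqueness and the continuation criterion, and $(i)$ follows in finitely many steps.

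Point $(ii)$ follows from Duhamel's formula, \eqref{nonlin} and $\|(e^{-ihH}-1)v\|_{L^2}\lesssim|h|^{s/2}\|v\|_{\H^s}$.

Finally, $\H^m$ is an algebra, so there is a local solution in $C\H^m$, which coincides with $u$. By \eqref{tame}, $\|N(\varrho;u)\|_{\H^m}\lesssim(1+\|u\|_{L^\infty})^{p-1}\|u\|_{\H^m}$. Since $u\in L^{p-1}([0,T];L^\infty)$, Gr\"onwall's lemma gives $(iii)$.
\end{proof}

The maximal time, the sets $\D_{t_0,t_1}$ and the maps $\Phi_{t_1,t_0}$ are obtained by countably many Picard iterations, and are therefore Borel. By uniqueness, $\Phi_{t_1,t_0}$ is a bijection from $\D_{t_0,t_1}$ onto $\D_{t_1,t_0}$, with inverse $\Phi_{t_0,t_1}$.

\begin{lem}\label{crit}
Let $d(p-1)=4$. If a solution of \eqref{nlsh} has finite maximal time $T$, then $\|u\|_{L^{p+1}([0,T)\times\R^d)}=\infty$.
\end{lem}

\begin{proof}
Suppose not. Since $(p+1)\alpha>d$, we have $z\in L^\infty_tL^{p+1}_x$, so $v\in L^{p+1}([0,T)\times\R^d)$. Let $I\subset[T-\eta,T)$ be a compact interval starting at $T-\eta$, and put $\mathcal Y=C(I;\H^s)\cap L^{p+1}(I;\W^{s,p+1})$. By \eqref{nonlin} and the Strichartz estimates, $v\in\mathcal Y$.

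For $1\le m\le p$, let $(q_m,r_m)$ be the admissible pair with $1-\frac2{r_m}=\frac{m-1}{p+1}$. Then $2\leq r_m\leq p+1$. By the Leibniz rule, Lemma~\ref{prod}\,$(ii)$ and H\"older's inequality, a monomial of $N(0;z+v)$ with $m$ factors $v$ or $\bar v$ is bounded in $L^{q_m'}(I;\W^{s,r_m'})$ by
\[
C\eta^{\frac{p-m}{p-1}}\|v\|_{L^{p+1}(I\times\R^d)}^{m-1}\|v\|_{\mathcal Y}.
\]
For $\eta$ small, these terms are absorbed in the Strichartz estimate. So $\|v\|_{\mathcal Y}\lesssim1+\|v(T-\eta)\|_{\H^s}$ uniformly in $I$, which contradicts Proposition~\ref{lwp}.
\end{proof}

\section{The random initial data and a criterion for absolute continuity}\label{S5}

\subsection{Decomposition into scales and regularity of the data}
Let $B_k=2^{-1/2}\sum_iB^i_ke_i$, where the $B^i$ are independent real Brownian motions. Their time variable $k$ plays the role of a frequency. With $c=1/\Gamma(a+1)$, put
\[
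Q_k^2=2ac\,k^{-2a-1}P_k,\qquad R_k^2=\int_k^\infty Q_\ell^2\,d\ell,\qquad\varphi_k=\int_0^kQ_\ell\,dB_\ell .
\]
Since $R_0^2=H^{-a}$, the law of $\varphi_\infty$ is $\mu_a$. The part $\varphi_\infty-\varphi_k$ which is still hidden at scale $k$ has the law of $R_k\xi$. We can write
\begin{equation}\label{Lambda}
R_k=\sqrt c\,k^{-a}\Lambda_k^{-1},\qquad\Lambda_k=\Lambda(H/k^2),\qquad\Lambda(x)^{-2}=2a\int_1^\infty\ell^{-2a-1}e^{-x/\ell^2}d\ell .
\end{equation}
The function $\Lambda$ is increasing, $\Lambda(0)=1$, and $\Lambda(x)$ is comparable to $(1+x)^{a/2}$. Moreover
\[
H^aR_k^2=\frac1{\Gamma(a)}\int_0^{H/k^2}y^{a-1}e^{-y}dy,
\]
so $H^{a/2}R_k$ is invertible and differs from $I$ by a Hilbert--Schmidt operator. Finally, the pointwise variance of the hidden part is
\begin{equation}\label{rho}
\varrho_k(x)=2ac\int_k^\infty\ell^{-2a-1}M_{1/\ell^2}(x,x)\,d\ell .
\end{equation}

\begin{lem}\label{data}
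For $k\ge1$ we have $\|\varrho_k\|_{\mathcal Z^{2\alpha}}\lesssim k^{-\delta}$, and $\|\varrho_k\|_{W^{m,\infty}}\lesssim_m1$ for all $m$. Almost surely $\varphi_\infty\in\D_0$ and, with random constants,
\[
\|\varphi_k-\varphi_\infty\|_{\D_0}\lesssim k^{-\delta},\qquad\|\varphi_k\|_{\H^m}\lesssim_mk^{m+d+1},\qquad k\geq 1.
\]
In particular $\mu_a(\D)=1$.
\end{lem}

\begin{proof}
For the first assertion, split \eqref{rho} into dyadic intervals and use \eqref{mehler} and $2\alpha<2a-d$.

Next, let $b>\alpha+d/2$ and $f=\sum c_ng_nh_n$ with $|c_n|\le\lambda_n^{-b}$. We claim that
\begin{equation}\label{moment}
\E\|\Pi_Kf\|_{\D_0}^2\lesssim K^{-\delta}.
\end{equation}
For all $j$ and $\beta$, the Gaussian variable $\partial_t^j\partial_x^\beta e^{-itH}\Pi_Kf(x)$ has variance at most
\[
CK^{4j-2b}\sum_ne^{-\lambda_n^2/K^2}|\partial^\beta h_n(x)|^2\lesssim K^{4j+2|\beta|+d-2b}e^{-|x|^2/(2K^2)},
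\]
as one sees by differentiating \eqref{mehler}. This bounds the moments of its norm in $L^\rho([0,2\pi]\times\R^d)$, with the weight $\langle x/K\rangle^4$. By the Gagliardo--Nirenberg inequality, passing to the supremum costs in total a factor $K^{C/\rho}$. Taking $\rho$ large proves \eqref{moment}.

Now $R_K\lesssim\min(H^{-a/2},K^{-a})\le K^{-\theta}H^{(\theta-a)/2}$. For $\theta>0$ small, we sum \eqref{moment} with $b=a-\theta$ over the dyadic blocks and get $\E\|\varphi_\infty-\varphi_K\|_{\D_0}^2\lesssim K^{-2\theta}$. Directly from the definition, $\E\|\varphi_K\|_{\H^m}^2\lesssim K^{2m+2d}$. By Doob's inequality, the same bounds hold for $\sup_{k\ge K}\|\varphi_k-\varphi_K\|_{\D_0}$ and $\sup_{k\le K}\|\varphi_k\|_{\H^m}$. The Borel--Cantelli lemma, applied to dyadic $K$, concludes the proof.
\end{proof}

\subsection{The criterion}
Fix an integer $m_0\ge\max(a,2)$, an open set $\mathcal O\subset(1,\infty)\times\H^{m_0}$ and a smooth map $\Psi:\mathcal O\to\H^{m_0}$. When $(k,\varphi_k)\in\mathcal O$, we define
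\begin{equation}\label{objects}
\begin{gathered}
Y_k=\Psi,\qquad A_k=D\Psi,\qquad b_k=\partial_k\Psi+\frac14\sum_iD^2\Psi[Q_ke_i,Q_ke_i],\\
X_k=(A_kP_k^{1/2})(A_kP_k^{1/2})^*-P_k,
\end{gathered}
\end{equation}
everything being evaluated at $(k,\varphi_k)$. The operator $A_kP_k^{1/2}$ is Hilbert--Schmidt from $L^2$ to $\H^{m_0}$, so $\Lambda_kX_k\Lambda_k$ is Hilbert--Schmidt. By It\^o's formula \cite[Chapter 4]{DZ} and localisation,
\[
dY_k=A_kQ_k\,dB_k+b_k\,dk
\]
as long as $(k,\varphi_k)$ stays in $\mathcal O$.

\begin{prop}\label{criterion}
Let $\mathcal G$ be an event and $Y$ a random element of $\H^{-1}$. Assume that almost surely on $\mathcal G$ we have $(k,\varphi_k)\in\mathcal O$ for large $k$, that $Y_k\to Y$ in $\H^{-1}$, and that the following hold with random constants:
\begin{enumerate}[$(i)$]
\item $\|R_k^{-1}b_k\|_{L^2}\lesssim k^{-1-\delta}$ for large $k$;
\item $\|\Lambda_k(X_k-X_\ell)\Lambda_k\|_{\HS}\lesssim\ell^{-\delta}$ for large $\ell$ and $\ell\le k\le2\ell$;
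\item the Hilbert--Schmidt limit $Z$ of $X_k$ satisfies $I+Z\ge c_0$ for some $c_0>0$.
\end{enumerate}
Then $\P(\mathcal G\cap\{Y\in E\})=0$ for every Borel set $E$ with $\mu_a(E)=0$.
\end{prop}

\begin{proof}
We may assume that $\delta<1$.

\textbf{Step 1: the reference covariance.} Fix integers $n,K\ge2$. For $k\ge K$, up to the exit time from $\mathcal O$, put
\[
\overline X_k=\frac KkX_K+\frac1k\int_K^kX_\ell\,d\ell,\qquad\Sigma_k=R_k^2+c\,k^{-2a}\overline X_k=R_k\big(I+\Lambda_k\overline X_k\Lambda_k\big)R_k .
\]
These processes are adapted and of class $C^1$. We have $k\overline X_k'=X_k-\overline X_k$ and
\[
(A_kQ_k)(A_kQ_k)^*=Q_k^2+2ac\,k^{-2a-1}X_k .
\]
Consequently
\begin{equation}\label{defect}
\Sigma_k'+(A_kQ_k)(A_kQ_k)^*=\frac{2a+1}k\,R_k\Lambda_k(X_k-\overline X_k)\Lambda_kR_k .
\end{equation}
Let $\tau=\tau_{n,K}$ be the first $k\ge K$ at which $(k,\varphi_k)\notin\mathcal O$, or at which one of the following inequalities fails:
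\begin{equation}\label{stop}
\begin{gathered}
\inf\operatorname{spec}\big(I+\Lambda_k\overline X_k\Lambda_k\big)>1/n,\\
k\|R_k^{-1}b_k\|_{L^2}+\|\Lambda_k(X_k-\overline X_k)\Lambda_k\|_{\HS}<k^{-\delta/2}.
\end{gathered}
\end{equation}

\textbf{Step 2: almost surely on $\mathcal G$, there is $n$ such that $\tau_{n,K}=\infty$ for all large $K$.} The operators $\Lambda_k$ commute and decrease with $k$. By dyadic summation, $(ii)$ therefore holds for all $k\ge\ell$. Hence, uniformly in large $K$,
\[
\|\Lambda_k(X_k-\overline X_k)\Lambda_k\|_{\HS}\lesssim\frac{K^{1-\delta}}k+\frac1k\int_K^k\ell^{-\delta}d\ell\lesssim k^{-\delta}.
\]
With $(i)$, this gives the second line of \eqref{stop} for large $K$.

For $k\ge\ell\ge\ell_0$ we have $\Lambda_kX_\ell\Lambda_k=\Lambda_kX_{\ell_0}\Lambda_k+O(\ell_0^{-\delta})$ in the Hilbert--Schmidt norm. By dominated convergence, $\Lambda_kX_{\ell_0}\Lambda_k$ tends to $X_{\ell_0}=Z+O(\ell_0^{-\delta})$ as $k\to\infty$. Since $\overline X_k$ is an average of the $X_\ell$ with $K\leq \ell\leq k$, we obtain
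\[
\lim_{K\to\infty}\ \sup_{k\ge K}\|\Lambda_k\overline X_k\Lambda_k-Z\|_{\HS}=0 .
\]
So the first line of \eqref{stop} holds for $n>1/c_0$ and $K$ large.

\textbf{Step 3: comparison of the laws.} Take $\Pi$, $f$ and $F$ as in Lemma~\ref{heat}. For $K\le k<\tau$ put $F_k=F(\Pi\Sigma_k\Pi,\Pi Y_k)$. By It\^o's formula, $F_k$ is the sum of a local martingale and of the integral of
\[
\frac14\operatorname{tr}\Big(\nabla^2F\,\Pi\big(\Sigma_k'+(A_kQ_k)(A_kQ_k)^*\big)\Pi\Big)+(\nabla F,\Pi b_k).
\]
The operator $R_k$ commutes with $\Pi$, and $\Pi R_k^2\Pi\le n\,\Pi\Sigma_k\Pi$ by \eqref{stop}. Lemma~\ref{heat} thus gives
\[
\|R_k\nabla F\|_{L^2}+\|R_k\nabla^2F\,R_k\|_{\HS}\le Cn .
\]
By \eqref{defect} and \eqref{stop}, the drift of $F_k$ is at most $Cnk^{-1-\delta/2}$, where $C$ depends only on $a$.

On $\mathcal G\cap\{\tau=\infty\}$ we have $\Pi\Sigma_k\Pi\to0$, and so $F_k\to f(\Pi Y)$. Take expectations along a localising sequence which increases to $\tau$. Since $F_k\ge0$, Fatou's lemma gives
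\begin{equation}\label{compare}
\E\big[\one_{\mathcal G\cap\{\tau=\infty\}}\phi(Y)\big]\le\E\big[\one_{\{\tau>K\}}\phi(Y_K+\Sigma_K^{1/2}\xi)\big]+C'nK^{-\delta/2}.
\end{equation}
Here $\phi=f\circ\Pi$, the noise $\xi$ is independent of $B$, and $C'$ depends only on $a$ and $\delta$. For any finite Borel measure on $\H^{-1}$, the function $\one_E$ is a limit in $L^1$ of such functions $\phi$. So \eqref{compare} holds for $\phi=\one_E$.

On $\{\tau>K\}$, Lemma~\ref{FH} shows that the conditional law of $Y_K+\Sigma_K^{1/2}\xi$ given $B$ is equivalent to $\mu_a$. The first term on the right of \eqref{compare} therefore vanishes, and
\[
\P\big(\mathcal G\cap\{\tau_{n,K}=\infty\}\cap\{Y\in E\}\big)\le C'nK^{-\delta/2}.
\]
Let $K\to\infty$ with $n$ fixed, using Fatou's lemma, and then take the union over $n$. Step 2 gives the result.
\end{proof}

\section{Estimation of the covariance and the drift, and proof of Theorem~\ref{thm2}}\label{S6}

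Translations in time, and the symmetry $u(t)\mapsto\bar u(-t)$, only change $\gamma$. Conjugation and $e^{itH}$ preserve $\mu_a$. Since $\Phi_{t_0,t_1}$ is the inverse of $\Phi_{t_1,t_0}$, it is enough to prove the following statement for $T>0$:
\begin{equation}\label{goal}
\mu_a(E)=0\quad\Longrightarrow\quad\P\big(\varphi_\infty\in\D_{0,T},\ e^{iTH}\Phi_{T,0}(\varphi_\infty)\in E\big)=0 .
\end{equation}

Let $\mathcal O$ be the set of $(k,\varphi)\in(1,\infty)\times\H^{m_0}$ for which the solution of
\begin{equation}\label{approx}
i\partial_tu-Hu=\gamma(t)N(\varrho_k;u),\qquad u(0)=\varphi,
\end{equation}
exists in $C([0,T];\H^{m_0})$, and put $\Psi(k,\varphi)=e^{iTH}u(T)$. The space $\H^{m_0}$ is an algebra and $k\mapsto\varrho_k\in W^{m_0,\infty}$ is smooth. So $\mathcal O$ is open and $\Psi$ is smooth.

We apply Proposition~\ref{criterion} with $\mathcal G=\{\varphi_\infty\in\D_{0,T}\}$ and, on $\mathcal G$, $Y=e^{iTH}\Phi_{T,0}(\varphi_\infty)$. Fix a point of $\mathcal G$ at which Lemma~\ref{data} holds. The rest of the proof is deterministic. The implicit constants may depend on this point, and $k$ is large.
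\medskip

\textbf{Step 1: convergence of the solutions.} Let $u=z+v$, with $z=e^{-itH}\varphi_\infty$, be the solution of \eqref{nlsh} with datum $\varphi_\infty$. Let $z^k=e^{-itH}\varphi_k$. By Proposition~\ref{lwp} and Lemma~\ref{data}, the solution $u^k=z^k+v^k$ of \eqref{approx} with datum $\varphi_k$ exists on $[0,T]$, and
\begin{gather}
\|z^k-z\|_{\mathcal Z^\alpha}+\|\varrho_k\|_{\mathcal Z^{2\alpha}}+\|v^k-v\|_{\mathcal X([0,T])}\lesssim k^{-\delta},\label{conv}\\
\|u^k\|_{L^{p-1}L^\infty}\lesssim1,\qquad\|u^k\|_{L^\infty\H^m}\lesssim_mk^{m+d+1}\quad(m\geq 2).\label{high}
\end{gather}
In particular $(k,\varphi_k)\in\mathcal O$ and $Y_k\to Y$ in $\H^{-1}$.
\medskip

\textbf{Step 2: convergence of the covariances.} The linearisation of \eqref{approx} at $u^k$ is \eqref{lin}, with
\[
V_k=\partial_\zeta N(\varrho_k;u^k),\qquad W_k=\partial_{\bar\zeta}N(\varrho_k;u^k).
\]
Define $V,W$ in the same way from $\varrho=0$ and $u$. The operators $A_k$ and $X_k$ of \eqref{objects} are then $A_k(T)$ and $X_k(T)$. Let us check the assumptions of Proposition~\ref{cov}.

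The potentials are homogeneous polynomials of degree $p-1$ in $u^k$, $\overline{u^k}$ and $\sqrt{\varrho_k}$. By Lemma~\ref{prod}\,$(i)$,
\[
|V_k|+|W_k|\lesssim\langle x\rangle^{-(p-1)\alpha}+|v^k|^{p-1},
\]
so they are bounded in $L^\infty_tL^2_x$ by \eqref{param}. Similarly, $|V_k-V|+|W_k-W|$ is at most a constant times
\[
\big(\langle x\rangle^{-\alpha}+|v^k|+|v|\big)^{p-2}\big(k^{-\delta}\langle x\rangle^{-\alpha}+|v^k-v|\big).
\]
For both choices of $(s,q,r)$, the function $|v^k|^{p-2}$ is bounded in $L^2_{t,x}$ and in $L^2_tL^\infty_x$. Hence \eqref{conv} gives
\begin{equation}\label{diff}
\|V_k-V\|_{L^1L^\infty}+\|W_k-W\|_{L^1L^\infty}+\|W_k-W\|_{L^2_{t,x}}\lesssim k^{-\delta}.
\end{equation}

By \eqref{param} we can choose $\sigma_1$ such that
\[
\sigma_0<\sigma_1\le\min(s/2,1/3),\qquad(p-1)\alpha>d/2+2\sigma_1 .
\]
The increments of $V_k$ and $W_k$ between the times $t$ and $t+h$ are at most a constant times
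\[
\big(\langle x\rangle^{-\alpha}+|v^k(t)|+|v^k(t+h)|\big)^{p-2}\big(|h|^{\sigma_1}\langle x\rangle^{2\sigma_1-\alpha}+|v^k(t+h)-v^k(t)|\big).
\]
Since $\langle x\rangle^{2\sigma_1-(p-1)\alpha}\in L^2$, Proposition~\ref{lwp}\,$(ii)$ shows that this is $O(|h|^{\sigma_1})$ in $L^2_{t,x}$.

Let $G$ be $\gamma_tV_k$ or $\gamma_tW_k$. Near the two ends of $[0,t]$ we use the bound in $L^\infty_tL^2_x$, and we get
\[
\|G(\cdot+h)-G\|_{L^2(\R^{1+d})}\lesssim|h|^{\sigma_1},\qquad|h|\le1 .
\]
Parseval's identity for the periodisation of $G$, with $h=1/J$, gives
\[
\sum_{J\le|j|<2J}\|\widehat G(j)\|_{L^2}^2\lesssim J^{-2\sigma_1}.
\]
So $[G]_\sigma\lesssim1$ for all $\sigma<\sigma_1$, uniformly in $t$ and $k$, and the same holds for $\gamma_tW$. Fix $\sigma\in(\sigma_0,\sigma_1)$. Interpolation with \eqref{diff} yields $[\gamma_t(W_k-W)]_\sigma\lesssim k^{-\delta}$. Proposition~\ref{cov} now gives
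\begin{equation}\label{XZ}
\sup_{t\in[0,T]}\|X_k(t)\|_{\HS}\lesssim1,\qquad\|X_k-Z(T)\|_{\HS}\lesssim k^{-\delta}.
\end{equation}
The operator $I+Z(T)=A(T)A(T)^*$ is positive and invertible. This is condition $(iii)$ of Proposition~\ref{criterion}.
\medskip

\textbf{Step 3: frequency localisation.} In this step and the next, the exponent $C$ does not depend on $m$. By \eqref{high}, the Sobolev embedding and interpolation, every derivative of $N$ in $(\zeta,\bar\zeta)$, evaluated at $(\varrho_k;u^k)$, is $O_m(k^{m+C})$ in $L^\infty_tW^{m,\infty}$.

Let $w$ solve the linearised equation with an additional source term $\gamma\mathcal F$. Gr\"onwall's lemma and the second inequality of \eqref{tame} give
\begin{equation}\label{linest}
\begin{aligned}
\|w\|_{L^\infty L^2}&\lesssim\|w(0)\|_{L^2}+\|\mathcal F\|_{L^1L^2},\\
\|w\|_{L^\infty\H^m}&\lesssim_m\|w(0)\|_{\H^m}+\|\mathcal F\|_{L^1\H^m}+k^{m+C}\|w\|_{L^\infty L^2}.
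\end{aligned}
\end{equation}
Only the $L^1L^\infty$ norms of the potentials enter the exponential, and these are bounded. Since $\|H^{m/2}P_k^{1/2}\|_{\HS}\lesssim_mk^{m+d}$, we obtain
\begin{equation}\label{HShigh}
\|H^{m/2}A_k(t)P_k^{1/2}\|_{\HS}+\|H^{m/2}X_k(t)\|_{\HS}\lesssim_mk^{m+C}.
\end{equation}

We shall use the following remark, for the norm of $L^2$ and for the Hilbert--Schmidt norm. Suppose that $\|f_k\|\lesssim k^{-\theta}$ and $\|H^{m/2}f_k\|\lesssim_mk^{m+C}$ for all $m\geq 2$. Interpolating with $m$ large, we get
\begin{equation}\label{interp}
\|H^{b/2}f_k\|\lesssim k^{b-\theta+\eta}\qquad\text{for all }b\ge0,\ \eta>0 .
\end{equation}

Let $\ell\le k\le2\ell$ and $X=X_k-X_\ell$. This operator is symmetric, so by looking at its matrix entries,
\[
\|\Lambda_kX\Lambda_k\|_{\HS}\lesssim\|X\|_{\HS}+k^{-2a}\|H^aX\|_{\HS}.
\]
By \eqref{XZ}, \eqref{HShigh} and \eqref{interp}, the right side is $O(k^{-\delta/2})$. This is condition $(ii)$.
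\medskip

\textbf{Step 4: the drift.} Let $w_i(t)=e^{-itH}A_k(t)Q_ke_i$ and $w_i^0(t)=e^{-itH}Q_ke_i$. Differentiate \eqref{approx} twice with respect to the datum, and once with respect to the parameter $k$. We find $b_k=e^{iTH}y(T)$, where $y$ solves the linearised equation with $y(0)=0$ and source $\gamma\mathcal F$. By \eqref{heatN},
\[
\mathcal F=\frac14\sum_i\Big(\partial_\zeta^2N\,w_i^2+2\,\partial_\zeta\partial_{\bar\zeta}N\,|w_i|^2+\partial_{\bar\zeta}^2N\,\bar w_i^2\Big)+\partial_k\varrho_k\;\partial_\zeta\partial_{\bar\zeta}N .
\]
For the free waves we have
\[
\sum_i(w_i^0)^2=0,\qquad\sum_i|w_i^0|^2=-2\,\partial_k\varrho_k .
\]
The first identity holds because the contributions of $h_n$ and $ih_n$ cancel, and the second is \eqref{rho}. So $\mathcal F$ would vanish if each $w_i$ were replaced by $w_i^0$. This cancellation is the purpose of the averaged nonlinearity.

Identify $\C$ with $\R^2$ and put
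\[
\Theta(t;x,x')=\sum_i\big(w_i(t,x)\otimes w_i(t,x')-w_i^0(t,x)\otimes w_i^0(t,x')\big).
\]
This is the matrix valued kernel of $2ac\,k^{-2a-1}e^{-itH}X_k(t)e^{itH}$, and we have just shown that
\[
|\mathcal F(t,x)|\lesssim\big(1+\|u^k(t)\|_{L^\infty}\big)^{p-2}|\Theta(t;x,x)| .
\]
For $b>d/2$, the Sobolev embedding in the first variable gives
\[
\|\Theta(t;x,x)\|_{L^2_x}\le\|\Theta(t)\|_{L^2_{x'}L^\infty_x}\lesssim k^{-2a-1}\|H^{b/2}X_k(t)\|_{\HS}.
\]
By \eqref{XZ}, \eqref{HShigh} and \eqref{interp}, it follows that
\[
\|\mathcal F\|_{L^1L^2}\lesssim k^{d/2-2a-1+\eta}\qquad\text{for all }\eta>0 .
\]
Also $\|\mathcal F\|_{L^1\H^m}\lesssim_mk^{m+C}$, by \eqref{tame}, \eqref{HShigh} and the Cauchy--Schwarz inequality in $i$. By \eqref{linest}, $b_k$ satisfies the same two bounds, in $L^2$ and in $\H^m$. Using \eqref{Lambda} and \eqref{interp}, we conclude that
\[
\|R_k^{-1}b_k\|_{L^2}\lesssim k^a\|b_k\|_{L^2}+\|b_k\|_{\H^a}\lesssim k^{-1-(a-d/2)+2\eta}.
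\]
Since $a>d/2$, this is condition $(i)$.
\medskip

Proposition~\ref{criterion} gives \eqref{goal}, and Theorem~\ref{thm2} is proved. \qed

\section{Scattering, blow-up, and proof of Theorems~\ref{thm1} and~\ref{thm3}}\label{S7}

\subsection{Proof of Theorem~\ref{thm1}}\label{S71}
By Lemma~\ref{FH} we may assume that $f=0$. After dividing the solution by $\varepsilon$, the datum has law $\mu_a$ and the lens transform solves \eqref{nlsh} with the \emph{constant} coefficient $\gamma=-\varepsilon^{p-1}$. Let $T(u_0)\in(0,\infty]$ be the maximal time for this equation. As the equation is autonomous,
\begin{equation}\label{shift}
T\big(\Phi_{\theta,0}(u_0)\big)=T(u_0)-\theta,\qquad0<\theta<T(u_0).
\end{equation}

Let $J\subset(0,\infty)$ be a Borel set of Lebesgue measure zero. By Fubini's theorem,
\[
\int_0^1\mu_a(T+\theta\in J)\,d\theta=0 .
\]
So there is a sequence $\theta_j\downarrow0$ such that the sets $E_j=\{T+\theta_j\in J\}$ are null. By \eqref{shift}, $\Phi_{\theta_j,0}$ sends $\{T\in J,\ T>\theta_j\}$ into $E_j$. Theorem~\ref{thm2} shows that $\mu_a(T\in J,\ T>\theta_j)=0$. Letting $j\to\infty$, we get
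\begin{equation}\label{ac}
\mu_a(T\in J)=0 .
\end{equation}

In particular $T\ne\pi/4$ almost surely. If $T<\pi/4$, then $T^*=\frac12\tan2T$ is finite, and Lemma~\ref{crit} gives case $(i)$. If $T>\pi/4$, then $e^{i\tau H}u(\tau)-u_0$ is continuous on $[0,\pi/4]$ with values in $\H^s\subset\H^{1/2}$, and \eqref{profile} gives case $(ii)$. The assertion on the law of $T^*$ is \eqref{ac}. \qed
\medskip

Let us justify the comments which follow the theorem. By \eqref{moment} and the independence of the low and high modes, every ball of $\D_0$ centred at $0$ has positive measure. Proposition~\ref{lwp}\,$(i)$, applied to the zero solution, then shows that $T>\pi/4$ with positive probability. If $a>d+1$, the measure $\mu_a$ has full support in $\H^1$. The data of negative energy form a non-empty open subset of $\H^1$, and they blow up in finite time \cite{Glassey}.

\subsection{Proof of Theorem~\ref{thm3}}
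Here $s=1$, $\alpha>1$ and $\gamma(t)=\cos2t$. We claim that
\begin{equation}\label{global}
\D_{t_0,t_1}=\D\qquad\text{for all }t_0,t_1\in[-\pi/4,\pi/4].
\end{equation}
By \eqref{profile}, $S_t=e^{i\tau H}\Phi_{\tau,0}$ with $\tau=\frac12\arctan2t$, including at $t=\pm\infty$. So Theorem~\ref{thm3} follows from \eqref{global} and Theorem~\ref{thm2}.

To prove the claim we follow the energy method of \cite{BKTV}. By symmetry it is enough to go forward in time, and by local existence we may assume that $t_0>-\pi/4$. Then $0\le\gamma\le1$ and $\gamma'\le C\gamma$ on $[t_0,\pi/4]$. We must bound $\|v\|_{\H^1}$ on the part of this interval where the solution exists.

We may compute with smooth solutions. Indeed, the spectral truncations of $z_0$ and $v_0$ converge in $\D_0$ and $\H^1$ once $\alpha$ is slightly decreased, and Proposition~\ref{lwp}\,$(i)$ applies. Write $N(u)=|u|^2u$ and $\mathbf D=(\nabla,x)$. By \eqref{Z},
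\[
\|\mathbf Dz\|_{L^\infty}+\|z\|_{L^4}+\|\langle x\rangle^{-1}z\|_{L^2}\lesssim1 .
\]
The energy $\mathcal E=\frac12\|v\|_{\H^1}^2+\frac\gamma4\|u\|_{L^4}^4$ satisfies
\begin{align*}
\mathcal E'&=\frac{\gamma'}4\|u\|_{L^4}^4+\gamma\big(N(u),\partial_tz\big)\\
&=\frac{\gamma'}4\|u\|_{L^4}^4+\gamma\big(N(u)-N(z),-iHz\big)+\frac\gamma4\frac d{dt}\|z\|_{L^4}^4 .
\end{align*}
The first term is at most $C\mathcal E$. The time integral of the last one is bounded, by an integration by parts. For the middle term we use $H=\mathbf D^*\mathbf D$ and
\[
|\mathbf D(N(u)-N(z))|\lesssim(|u|^2+|z|^2)|\mathbf Dv|+(|v|^2+|z||v|)|\nabla z| .
\]
This term is therefore at most a constant times
\[
\gamma\big(\|u\|_{L^4}^2+1\big)\|v\|_{\H^1}+\|v\|_{L^2}^2+\|\langle x\rangle^{-1}z\|_{L^2}\|\langle x\rangle v\|_{L^2}\lesssim1+\mathcal E .
\]
By Gr\"onwall's lemma $\mathcal E$ is bounded, and Proposition~\ref{lwp} shows that the solution extends beyond $\pi/4$. This proves \eqref{global}. \qed

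\end{document}
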